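\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{subsection}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\OO}{\mathcal{O}}
\DeclareMathOperator{\mld}{mld}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Precise Inversion of Adjunction]{Precise Inversion of Adjunction via Twisted Dilatations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We deduce the precise inversion of adjunction of Shokurov and Koll\'ar, for all pairs of plt type, from the lower semicontinuity of minimal log discrepancies on a fixed variety, which is the main theorem of a recent preprint of Landi. It follows that minimal log discrepancies are also lower semicontinuous in families of klt singularities. Both conclusions are known to fail for log canonical singularities.
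\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
All varieties are defined over $\CC$. A \emph{pair} $(X,\Delta)$ consists of a normal variety and an effective $\RR$-divisor such that $K_X+\Delta$ is $\RR$-Cartier. A \emph{divisorial valuation} is a valuation $v=c\cdot\ord_E$, where $E$ is a prime divisor over $X$ and $c$ is a positive \emph{integer}. Its log discrepancy $A_{X,\Delta}(v)$ is $c$ times that of $E$. Let $x\in X$ be a point of positive codimension, not necessarily closed. If the pair is log canonical (lc) at $x$, the \emph{minimal log discrepancy} $\mld_x(X,\Delta)$ is the minimum of $A_{X,\Delta}(v)$ over the divisorial valuations with center $x$. Otherwise it is $-\infty$. For a nowhere dense closed subset $W$ we put $\mld_W=\inf_{x\in W}\mld_x$.

In a pair written $(X,S+B)$, the divisor $S$ is always prime and not contained in $\Supp B$. We say that $(X,S)$ is \emph{of plt type} at $x\in S$ if there is a purely log terminal pair $(X,S+\Theta)$ on a neighborhood of $x$. In that case $S$ is normal near $x$, and the different is defined by $(K_X+S+B)|_S=K_S+\Diff_S B$. For example, if $X$ is $\QQ$-Gorenstein and $S$ is a Cartier divisor with klt singularities, then $(X,S)$ is of plt type along $S$. We follow \cite{KM, Kollar} for the remaining terminology.

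\subsection{}
The \emph{precise inversion of adjunction} conjecture of Shokurov and Koll\'ar \cite{Shokurov}, \cite[Chapter 17]{FA} predicts that $(X,S+B)$ and $(S,\Diff_SB)$ have the same minimal log discrepancies. Its qualitative forms are theorems: the first pair is plt, respectively lc, near $S$ exactly when the second is klt, respectively lc \cite{FA, Kawakita}. The minimal model program handles log discrepancies that are at most $1$ (see \cite{BCHM} and \cite[\S7.1]{Kollar}). Beyond that range, results in arbitrary dimension have come from arc spaces and have required special singularities. Ein, Musta\c{t}\u{a} and Yasuda treated smooth $X$ \cite{EMY}, Ein and Musta\c{t}\u{a} treated local complete intersections \cite{EM}, and Nakamura and Shibata treated klt hyperquotient singularities \cite{NS1}. Nakamura and Shibata then found a counterexample in which $S$ is lc but not klt \cite{NS2}. This left the klt case open.

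Semicontinuity has a parallel history. Ambro \cite{Ambro} conjectured the following statement.

\begin{theorem}[Landi {\cite[Theorem 1.1]{Landi}}]\label{LSC}
For every pair $(Y,\Gamma)$, the function $p\mapsto\mld_p(Y,\Gamma)$ is lower semicontinuous on the closed points of $Y$.
\end{theorem}

The version in which the variety itself moves in a family was studied by Nakamura \cite{Nakamura}. It is false for lc fibers \cite{NS2}. For klt fibers Landi obtains it when the family of varieties is a product, and leaves the general case open \cite[Remark 1.3]{Landi}.

\subsection{}
In this note we answer both questions, with no restriction on the dimension or on the type of klt singularity.

\begin{theorem}\label{PIA}
Let $(X,S+B)$ be a pair and let $x\in S$ be a point of codimension at least two in $X$. If $(X,S)$ is of plt type at $x$, then
$$\mld_x(X,S+B)=\mld_x(S,\Diff_SB).$$
\end{theorem}

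Here $S$ need not be $\QQ$-Cartier, and $(X,S+B)$ itself need not be plt.

Let $\pi\colon X\to T$ be a flat morphism with normal fibers onto a smooth variety. A \emph{relative boundary} is an effective $\RR$-divisor $B$ on $X$ whose support contains no component of a fiber and for which $K_X+B$ is $\RR$-Cartier. Restricting it on the smooth locus of $\pi$ gives pairs $(X_t,B_t)$ with $(K_X+B)|_{X_t}=K_{X_t}+B_t$.

\begin{theorem}\label{families}
Suppose that there is a relative boundary $\Theta$ with $(X_t,\Theta_t)$ klt for all $t$. Let $B$ be any relative boundary. Let $W\subset X$ be closed and proper over $T$, with each $W_t$ nonempty and nowhere dense in $X_t$. Then
$$t\mapsto\mld_{W_t}(X_t,B_t)$$
is lower semicontinuous on the closed points of $T$.
\end{theorem}

Both proofs depend on Theorem \ref{LSC}. We quote it from a recent preprint and have not verified its proof independently. Every other input is standard. What we prove without appeal to \cite{Landi} is that Ambro's conjecture in dimension $n+1$ implies Theorem \ref{PIA} in dimension $n$, and Theorem \ref{families} for fibers of dimension $n-1$.

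\subsection{}
Both theorems come from the following statement, which allows us to push a valuation towards $S$ without increasing its log discrepancy.

\begin{theorem}\label{push}
Let $(X,S+B)$ be an lc pair with $X$ affine, and suppose that $rS=\dv(h)$ for a regular function $h$ and an integer $r\geq1$. For every divisorial valuation $v$ with center $x\in S$ there is a divisorial valuation $v'$ with center $x$ such that
$$v'(h)\geq v(h)+r\qquad\text{and}\qquad A_{X,S+B}(v')\leq A_{X,S+B}(v).$$
\end{theorem}

For smooth $X$ this is the mechanism of \cite{EMY}. A valuation corresponds to a family of arcs, and raising the order of contact with $S$ imposes one more equation on that family. On a singular variety the codimension of a family of arcs no longer computes the log discrepancy. We therefore adjoin to $X$ the parameter $t$ of the arc and the leading coefficient $y$ of the equation of $S$ along it. The result is a variety of dimension $\dim X+1$, on which the extra equation is $y=0$. Theorem \ref{LSC} then takes the place of Krull's principal ideal theorem.

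For $r=1$ this variety is a dilatation in the sense of N\'eron. For $r>1$ we take $y$ to be the leading coefficient of $h^{1/r}$, a series in fractional powers of $t$. This is the device by which Denef and Loeser \cite{DL} parametrize twisted arcs on a quotient singularity.

\section{The Case of a Cartier Divisor.}

\subsection{}
We begin with two lemmas that are also used in the general case. The first is Ambro's reformulation of semicontinuity \cite{Ambro}, and it is the only place where Theorem \ref{LSC} enters.

\begin{lemma}\label{specialize}
Let $(Y,\Gamma)$ be a pair, let $\eta\in Y$ be a point of positive codimension, and let $p$ be a point of codimension one in $\overline{\{\eta\}}$. Then
$$\mld_p(Y,\Gamma)\leq\mld_\eta(Y,\Gamma)+1.$$
\end{lemma}

\begin{proof}
We may assume that the pair is lc at $p$ and, after shrinking $Y$, that it is lc. For any point $\xi$ and a general closed point $q\in\overline{\{\xi\}}$ we have $\mld_q=\mld_\xi+\dim\overline{\{\xi\}}$ by \cite[Proposition 2.1]{Ambro}. Apply this to $\xi=\eta$. By Theorem \ref{LSC}, the inequality $\mld_q\leq\mld_\eta+\dim\overline{\{\eta\}}$ then holds at every closed point of $\overline{\{\eta\}}$. Now take $q$ general in $\overline{\{p\}}$.
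\end{proof}

Given a pair $(X,\Delta)$ with function field $K$, let $t$ be the coordinate on $\Aff^1$ and put
$$\Delta^+=\Delta\times\Aff^1+X\times\{0\}.$$
If $(X,\Delta)$ is lc, then so is $(X\times\Aff^1,\Delta^+)$. The \emph{Gauss extension} of a divisorial valuation $v$ is the valuation of $K(t)$ given by
$$\sum_i f_it^i\mapsto\min_i\,(v(f_i)+i).$$
Its value group is $\ZZ$.

\begin{lemma}\label{product}
Let $w$ be a divisorial valuation over $X\times\Aff^1$ whose restriction $v$ to $K$ is nontrivial. Then $v$ is divisorial and
$$A_{X\times\Aff^1,\Delta^+}(w)\geq A_{X,\Delta}(v).$$
The Gauss extension of a divisorial valuation is divisorial, and for it equality holds.
\end{lemma}

\begin{proof}
The values of $v$ are integers. The residue field of $w$ has transcendence degree $\dim X$ over $\CC$, and at most one over the residue field of $v$. Hence $v=c\cdot\ord_E$ by \cite[Lemma 2.45]{KM}.

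Let $X'\to X$ be a resolution on which $E$ appears, and put $a=A_{X,\Delta}(\ord_E)$. The center of $w$ on $X'\times\Aff^1$ lies over the generic point of $E$. Over a neighborhood of that point, the crepant pull-back of $\Delta^+$ is $D-a(E\times\Aff^1)$, where $D=E\times\Aff^1+X'\times\{0\}$. Therefore
$$A_{X\times\Aff^1,\Delta^+}(w)=A_{X'\times\Aff^1,D}(w)+ac.$$
The first term on the right is nonnegative, because $D$ is reduced and has simple normal crossings there. The Gauss extension is the monomial valuation with weights $(c,1)$ along the two components of $D$. It is thus divisorial, and for it this term vanishes.
\end{proof}

\subsection{Step I}\label{StepI}
We prove Theorem \ref{push} for $r=1$. Write $\Delta=S+B$ and $m=v(h)>0$, and consider
$$Y=\{t^my=h\}\subset X\times\Aff^2.$$
The projection $Y\to X$ is a base change of the map $(t,y)\mapsto t^my$, so it is flat with Cohen--Macaulay fibers. Its generic fiber is integral. Moreover $Y$ is smooth over the complement of the singular loci of $X$ and $S$. By Serre's criterion $Y$ is a normal variety.

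The morphism $Y\to X\times\Aff^1$ that forgets $y$ is birational. Let $\Delta_Y$ be the crepant pull-back of $\Delta^+$. Since
$$\frac{dh}{h}\wedge\frac{dt}{t}=\frac{dy}{y}\wedge\frac{dt}{t},$$
we have $\Delta_Y=\dv(t)+\dv(y)+B_Y$, where $B_Y$ is the flat pull-back of $B$. Thus $\Gamma=\Delta_Y-\dv(y)$ is effective and $(Y,\Gamma)$ is an lc pair. Every divisorial valuation $u$ with a center on $Y$ satisfies
\begin{equation}\label{compare}
A_{Y,\Gamma}(u)=A_{X\times\Aff^1,\Delta^+}(u)+u(y).
\end{equation}

Let $w$ be the Gauss extension of $v$. As $m>0$, for $f_j\in\OO(X)$ we have
\begin{equation}\label{gauss}
w\Big(\sum_jf_j\,(h/t^m)^j\Big)=\min_jv(f_j).
\end{equation}
It follows that $w(y)=0$ and that the center of $w$ on $Y$ is the generic point $\eta$ of $\overline{\{x\}}\times\{0\}\times\Aff^1$. By \eqref{compare} and Lemma \ref{product},
$$\mld_\eta(Y,\Gamma)\leq A_{Y,\Gamma}(w)=A_{X,\Delta}(v).$$

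Let $p$ be the generic point of $\overline{\{x\}}\times\{0\}\times\{0\}$. Lemma \ref{specialize} gives a divisorial valuation $u'$ with center $p$ and $A_{Y,\Gamma}(u')\leq A_{X,\Delta}(v)+1$. Its restriction $v'$ to $K$ has center $x$. Both $u'(t)$ and $u'(y)$ are positive integers. Using \eqref{compare} and Lemma \ref{product} again, we find that $v'$ is divisorial and
$$A_{X,\Delta}(v')+1\leq A_{Y,\Gamma}(u')\leq A_{X,\Delta}(v)+1.$$
Finally $v'(h)=m\,u'(t)+u'(y)\geq m+1$, as required.

\subsection{Step II}\label{StepII}
We now pass from Theorem \ref{push} to adjunction. This step is written for any $r$, so that we can reuse it.

\subsubsection{}\label{resolution}
Let $(X,S+B)$ be lc with $S$ normal, and let $x\in S$ have codimension at least two in $X$. Choose a log resolution $\mu\colon X'\to X$ and write
$$\mu^*(K_X+S+B)=K_{X'}+S'+\sum_j(1-a_j)E_j.$$
Here $S'$ is the strict transform of $S$. We arrange that $S'+\sum E_j$ has simple normal crossings and contains the exceptional locus, and that $\mu^{-1}(\overline{\{x\}})$ is a union of some of the $E_j$. All $a_j$ are nonnegative. Since $(X',S'+\sum E_j)$ is lc, every divisorial valuation over $X$ satisfies
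\begin{equation}\label{lower}
A_{X,S+B}(v)\geq\sum_ja_j\,v(E_j).
\end{equation}
The pull-back of $K_S+\Diff_SB$ to $S'$ is $K_{S'}+\sum(1-a_j)E_j|_{S'}$, so the analogous inequality holds over $S$. Put
$$J=\{j:\mu(E_j)=\overline{\{x\}}\},\qquad J_S=\{j\in J:x\in\mu(E_j\cap S')\}.$$
A valuation over $X$ with center $x$ is centered in some $E_j$ with $j\in J$. A valuation over $S$ with center $x$ is centered in some $E_j\cap S'$ with $j\in J_S$. The two inequalities therefore give
\begin{equation}\label{minima}
\mld_x(X,S+B)=\min_{j\in J}a_j,\qquad\mld_x(S,\Diff_SB)=\min_{j\in J_S}a_j.
\end{equation}
In particular the first number is at most the second.

\subsubsection{}\label{conclusion}
Suppose in addition that $X$ is affine, that $rS=\dv(h)$, and that the pair is plt with $\lfloor B\rfloor=0$. Assume Theorem \ref{push} for this value of $r$. All the $a_j$ are now positive, and we can set
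$$a=\mld_x(X,S+B),\qquad\lambda=\max_j\frac{\ord_{E_j}(h)}{a_j}.$$
If the center of a divisorial valuation $v$ on $X'$ does not lie in $S'$, then \eqref{lower} gives
$$v(h)=\sum_j\ord_{E_j}(h)\,v(E_j)\leq\lambda\,A_{X,S+B}(v).$$

Start with a valuation that computes $a$, and apply Theorem \ref{push} repeatedly. We reach a divisorial valuation $v$ with center $x$ such that $A_{X,S+B}(v)\leq a$ and $v(h)>\lambda a$. Its center on $X'$ must lie in $S'$. That center also lies in some $E_j$ with $j\in J$, and so $j\in J_S$. By \eqref{lower} we have $a_j\leq a$. Hence the two minima in \eqref{minima} are equal.

Together with Step I, this proves Theorem \ref{PIA} when the pair is plt and $S$ is Cartier.

\section{The General Case.}

\subsection{}
The argument of \ref{StepI} loses $1$ in Lemma \ref{specialize} and recovers it from the inequality $u'(y)\geq1$. If $S$ is only $\QQ$-Cartier, the order of a valuation along the strict transform of $S\times\Aff^1$ may be a small fraction, which is not enough. We therefore pass to a cover on which this strict transform is a reduced principal divisor.

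\subsection{The Twisted Dilatation.}\label{twisted}
We keep the hypotheses of Theorem \ref{push}, and write $\Delta=S+B$ and $m=v(h)>0$.

\subsubsection{}
Choose an element $y$ of an algebraic closure of $K(t)$ with
$$t^my^r=h.$$
Put $L=K(t,y)$, and let $Y$ be the spectrum of the integral closure of $\OO(X)[t,y]$ in $L$. Thus $Y$ is the normalization of a component of the hypersurface $\{t^my^r=h\}\subset X\times\Aff^2$. The morphism $\rho\colon Y\to X\times\Aff^1$ that forgets $y$ is dominant and generically finite. Define $\Delta_Y$ by
$$K_Y+\Delta_Y=\rho^*(K_{X\times\Aff^1}+\Delta^+),$$
where the canonical divisors are those of a rational top form and of its pull-back. Set $\Gamma=\Delta_Y-\dv(y)$.

\begin{lemma}\label{effective}
The divisor $\Gamma$ is effective, and $(Y,\Gamma)$ is an lc pair. Every divisorial valuation $u$ with a center on $Y$ satisfies
\begin{equation}\label{compare2}
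A_{Y,\Gamma}(u)=A_{X\times\Aff^1,\Delta^+}(u|_{K(t)})+u(y).
\end{equation}
\end{lemma}

\begin{proof}
By construction $K_Y+\Gamma$ is $\RR$-Cartier. Under a crepant generically finite morphism, the log discrepancy of a divisor is multiplied by the ramification index (see the proof of \cite[Proposition 5.20]{KM}). This says that $A_{Y,\Delta_Y}(u)=A_{X\times\Aff^1,\Delta^+}(u|_{K(t)})$, and \eqref{compare2} follows. Its right side is nonnegative. It remains to show that $\Gamma\geq0$.

The fibers of $Y\to X$ have dimension at most one, so no divisor of $Y$ maps into a subset of codimension two in $X$. We may thus assume that $X$ and $S$ are smooth and that $S\cap\Supp B=\emptyset$. Over $X\setminus S$ the functions $t$ and $y$ are units and $\rho$ is \'etale. There $\Gamma$ is the pull-back of $B$, which is effective.

Near a point of $S$ choose analytic coordinates $s,z_2,\dots,z_n$ with $h=s^r$. Write $d=\gcd(m,r)$, $m=dm'$ and $r=dr'$. The hypersurface is the union of the branches $t^{m'}y^{r'}=\zeta s^{r'}$ with $\zeta^d=1$. Each branch is the image of a map
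$$(\tau,y,z)\mapsto(s,t,y,z)=(\xi\,y\,\tau^{m'},\ \tau^{r'},\ y,\ z),\qquad\zeta\xi^{r'}=1.$$
This map is finite, and it is generically injective because $\gcd(m',r')=1$. So it is the normalization of the branch, and $\tau,y,z_2,\dots,z_n$ are coordinates on $Y$. From
$$\frac{ds}{s}\wedge\frac{dt}{t}=r'\,\frac{dy}{y}\wedge\frac{d\tau}{\tau}$$
we get $\Delta_Y=\dv(\tau)+\dv(y)$ in this chart. Hence $\Gamma=\dv(\tau)$ there.
\end{proof}

\subsection{Step I}
We prove Theorem \ref{push} for arbitrary $r$.

\subsubsection{}
Let $w$ be the Gauss extension of $v$, and let $u$ be an extension of $w$ to $L$. The field $L$ is obtained by extracting a root of $h/t^m$, which is a unit for $w$. The residue characteristic is zero, so the extension is unramified at $u$. Thus $u$ has value group $\ZZ$, it is divisorial, and $u(y)=0$. It is nonnegative on $\OO(X)[t,y]$, so it has a center $\eta$ on $Y$. By \eqref{compare2} and Lemma \ref{product},
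$$\mld_\eta(Y,\Gamma)\leq A_{Y,\Gamma}(u)=A_{X,\Delta}(v).$$

\subsubsection{}
Formula \eqref{gauss} shows that the residue of $y^r$ is transcendental over the residue field of $x$. Hence the finite morphism $Y\to X\times\Aff^2$ maps $\overline{\{\eta\}}$ onto $\overline{\{x\}}\times\{0\}\times\Aff^1$. Choose $p\in\overline{\{\eta\}}$ over the generic point of $\overline{\{x\}}\times\{0\}\times\{0\}$. By finiteness, $p$ has codimension one in $\overline{\{\eta\}}$.

By Lemmas \ref{effective} and \ref{specialize} there is a divisorial valuation $u'$ with center $p$ and $A_{Y,\Gamma}(u')\leq A_{X,\Delta}(v)+1$. The restriction $v'=u'|_K$ has center $x$. The regular functions $t$ and $y$ vanish at $p$, so $u'(t)\geq1$ and $u'(y)\geq1$. By Lemma \ref{product} and \eqref{compare2}, the valuation $v'$ is divisorial and
$$A_{X,\Delta}(v')\leq A_{Y,\Gamma}(u')-u'(y)\leq A_{X,\Delta}(v).$$
Also $v'(h)=m\,u'(t)+r\,u'(y)\geq m+r$. This proves Theorem \ref{push}.

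\subsection{Step II}
We now prove Theorem \ref{PIA}. The statement is local at $x$. So we take $X$ affine and fix a plt pair $(X,S+\Theta)$ with $\lfloor\Theta\rfloor=0$. By Theorem \ref{push} and \ref{conclusion}, the theorem holds when $(X,S+B)$ is plt at $x$ and $S$ is $\QQ$-Cartier. We remove these two assumptions.

\subsubsection{}\label{small}
Suppose that $(X,S+B)$ is plt, with $S$ arbitrary. Choose an effective divisor $D\sim S$ that does not contain $S$. For small $\epsilon>0$ the pair $(X,S+\Theta+\epsilon(D-S))$ is klt. By \cite{BCHM} (see \cite[Exercise 90]{Exercises}), the algebra $\bigoplus_{k\geq0}\OO_X(-kS)$ is therefore finitely generated. Its $\Proj$ is a normal variety with a small projective birational morphism $\nu\colon\tilde X\to X$. The strict transform $\tilde S$ is $\QQ$-Cartier, and $-\tilde S$ is $\nu$-ample \cite[Lemma 6.2]{KM}.

Every curve contracted by $\nu$ meets $\tilde S$ negatively, and so lies in $\tilde S$. As the fibers of $\nu$ are connected, we get $\nu^{-1}(S)=\tilde S$. The pair $(\tilde X,\tilde S+\tilde B)$ is plt and crepant over $(X,S+B)$. Consequently $(\tilde S,\Diff_{\tilde S}\tilde B)$ is crepant over $(S,\Diff_SB)$.

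Let $\tilde x$ be the center on $\tilde X$ of a valuation that computes $\mld_x(X,S+B)$. It lies on $\tilde S$ and maps to $x$, so it has codimension at least two in $\tilde X$. The $\QQ$-Cartier case gives
$$\mld_x(X,S+B)=\mld_{\tilde x}(\tilde X,\tilde S+\tilde B)=\mld_{\tilde x}(\tilde S,\Diff_{\tilde S}\tilde B)\geq\mld_x(S,\Diff_SB).$$
The opposite inequality follows from \eqref{minima}.

\subsubsection{}
For general $B$ put $B_\epsilon=(1-\epsilon)B+\epsilon\Theta$, where $0<\epsilon\leq1$.

Suppose that $(X,S+B)$ is lc at $x$. Then $(X,S+B_\epsilon)$ is plt at $x$, and \ref{small} applies to it. Choose the resolution in \ref{resolution} to serve for both $B$ and $\Theta$. The numbers $a_j$ are affine functions of $\epsilon$, so both minima in \eqref{minima} are continuous for $0\leq\epsilon\leq1$. Letting $\epsilon\to0$ gives the equality for $B$.

Suppose that $(X,S+B)$ is not lc at $x$. If $(S,\Diff_SB)$ were lc at $x$, then $(S,\Diff_SB_\epsilon)$ would be klt at $x$ for every $\epsilon>0$. By the classical inversion of adjunction \cite[Theorem 4.9]{Kollar}, the pair $(X,S+B_\epsilon)$ would be plt at $x$ for every $\epsilon>0$. In the limit $(X,S+B)$ would be lc at $x$, a contradiction. So both sides are $-\infty$, and Theorem \ref{PIA} is proved.

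\subsubsection{}
The theorem also shows how to repair the formula outside the plt type case. One has to restrict to all the boundary components of a dlt modification, and not only to the strict transform of $S$.

\begin{corollary}
Let $(X,S+B)$ be lc with $S$ $\QQ$-Cartier, and let $x\in S$ satisfy $\mld_x(X,S+B)>0$. Let $\nu\colon(\tilde X,\tilde\Delta)\to(X,S+B)$ be a $\QQ$-factorial dlt modification, and let $S_1,\dots,S_k$ be the components of $\lfloor\tilde\Delta\rfloor$. Then
$$\mld_x(X,S+B)=\min\big\{\mld_{\tilde x}\big(S_i,\Diff_{S_i}(\tilde\Delta-S_i)\big):1\leq i\leq k,\ \tilde x\in S_i,\ \nu(\tilde x)=x\big\}.$$
\end{corollary}

\begin{proof}
Since $\nu$ is crepant, the left side is the minimum of $\mld_{\tilde x}(\tilde X,\tilde\Delta)$ over the points $\tilde x$ above $x$. The set $\nu^{-1}(S)=\Supp\nu^*S$ is a union of some of the $S_i$, so each such $\tilde x$ lies on some $S_i$. It is not the generic point of any $S_i$, because the left side is positive. Each pair $(\tilde X,S_i)$ is plt, so Theorem \ref{PIA} applies at $\tilde x$.
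\end{proof}

\subsection{Families.}
It remains to prove Theorem \ref{families}. Write $\phi(t)=\mld_{W_t}(X_t,B_t)$. The hypotheses are preserved by base change to any smooth variety, if we allow the total space to be a disjoint union of normal varieties.

\subsubsection{}\label{generic}
Let $\phi_T$ be the infimum of $\mld_\eta(X,B)$ over the points $\eta\in W$ above the generic point of $T$. We claim that this infimum is attained, and that $\phi=\phi_T$ on a dense open subset of $T$.

Take a log resolution of $(X,B)$ on which the preimage of $W$ is part of the simple normal crossings divisor. After shrinking $T$, the resolution and all the strata of this divisor are smooth and surjective over $T$. After shrinking further, the resolution restricts to a log resolution of each $(X_t,B_t)$, with the same coefficients. If a component of negative log discrepancy meets the preimage of $W$, then $\phi(t)$ and $\phi_T$ are both $-\infty$. Otherwise both are the least log discrepancy of a component of that preimage. In either case the infimum is attained, which proves the claim.

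\subsubsection{}\label{curve}
Suppose that $T$ is a curve and that $0\in T$ is a closed point. We show that $\phi(0)\leq\phi_T$.

Choose $\eta\in W$ above the generic point of $T$ with $\mld_\eta(X,B)=\phi_T$. Since $W$ is proper over $T$, the closure $\overline{\{\eta\}}$ meets $X_0$. Let $x$ be a generic point of the intersection. It has codimension one in $\overline{\{\eta\}}$. It lies in $W_0$, so it has codimension at least two in $X$.

Near $x$ the fiber $X_0$ is a normal prime Cartier divisor. The differents of $B$ and $\Theta$ on it are $B_0$ and $\Theta_0$. As $(X_0,\Theta_0)$ is klt, the pair $(X,X_0+\Theta)$ is plt near $x$ by \cite[Theorem 4.9]{Kollar}. Hence
$$\phi(0)\leq\mld_x(X_0,B_0)=\mld_x(X,X_0+B)\leq\mld_x(X,B)-1\leq\mld_\eta(X,B).$$
The equality is Theorem \ref{PIA}. The inequality after it holds because a divisorial valuation with center $x$ has order at least one along $X_0$. The last inequality is Lemma \ref{specialize}.

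\subsubsection{}
Now let $T$ be arbitrary, and fix $a\in\RR$. Let $Z$ be an irreducible component of the closure of the set $\{\phi\leq a\}$. By \ref{generic}, applied over the smooth locus of $Z$, the function $\phi$ is constant on a dense open subset $U\subset Z$. Its value there is at most $a$.

Any closed point $z\in Z\setminus U$ lies in the image of a morphism from a smooth connected curve to $Z$ whose image meets $U$. Applying \ref{generic} and \ref{curve} over this curve gives $\phi(z)\leq a$. So the set $\{\phi\leq a\}$ is closed, and Theorem \ref{families} follows.

\begin{thebibliography}{99}

\bibitem{Ambro}
F.~Ambro, \emph{On minimal log discrepancies}, Math. Res. Lett. \textbf{6} (1999), 573--580.

\bibitem{BCHM}
C.~Birkar, P.~Cascini, C.~D.~Hacon, and J.~McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. \textbf{23} (2010), 405--468.

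\bibitem{DL}
J.~Denef and F.~Loeser, \emph{Motivic integration, quotient singularities and the McKay correspondence}, Compositio Math. \textbf{131} (2002), 267--290.

\bibitem{EM}
L.~Ein and M.~Musta\c{t}\u{a}, \emph{Inversion of adjunction for local complete intersection varieties}, Amer. J. Math. \textbf{126} (2004), 1355--1365.

\bibitem{EMY}
L.~Ein, M.~Musta\c{t}\u{a}, and T.~Yasuda, \emph{Jet schemes, log discrepancies and inversion of adjunction}, Invent. Math. \textbf{153} (2003), 519--535.

\bibitem{Kawakita}
M.~Kawakita, \emph{Inversion of adjunction on log canonicity}, Invent. Math. \textbf{167} (2007), 129--133.

\bibitem{Exercises}
J.~Koll\'ar, \emph{Exercises in the birational geometry of algebraic varieties}, Analytic and algebraic geometry, IAS/Park City Math. Ser., vol.~17, Amer. Math. Soc., 2010.

\bibitem{Kollar}
J.~Koll\'ar, \emph{Singularities of the minimal model program}, Cambridge Tracts in Mathematics, vol.~200, Cambridge University Press, 2013.

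\bibitem{FA}
J.~Koll\'ar et al., \emph{Flips and abundance for algebraic threefolds}, Ast\'erisque \textbf{211} (1992).

\bibitem{KM}
J.~Koll\'ar and S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Tracts in Mathematics, vol.~134, Cambridge University Press, 1998.

\bibitem{Landi}
A.~Landi, \emph{Minimal log discrepancies are lower semicontinuous and bounded}, preprint (2026), arXiv:2611.30971.

\bibitem{Nakamura}
Y.~Nakamura, \emph{On semi-continuity problems for minimal log discrepancies}, J. Reine Angew. Math. \textbf{711} (2016), 167--187.

\bibitem{NS1}
Y.~Nakamura and K.~Shibata, \emph{Inversion of adjunction for quotient singularities}, Algebr. Geom. \textbf{9} (2022), 214--265.

\bibitem{NS2}
Y.~Nakamura and K.~Shibata, \emph{A counterexample to the PIA conjecture for minimal log discrepancies}, preprint (2024).

\bibitem{Shokurov}
V.~V.~Shokurov, \emph{Three-dimensional log perestroikas}, Izv. Ross. Akad. Nauk Ser. Mat. \textbf{56} (1992), 105--203.

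\end{thebibliography}

\end{document}
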